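\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ham}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SL}{\mathcal{S}_L}
\newcommand{\KK}{\mathsf{K}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\g}{\mathsf{g}}
\newcommand{\uu}{\mathsf{u}}
\newcommand{\WW}{\mathsf{W}}
\newcommand{\pa}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\wh}{\widehat}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\osc}{\operatorname{osc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
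\newtheorem*{rmk*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Planar symplectic ensembles beyond the Pfaffian temperature]{Universality of planar symplectic ensembles beyond the Pfaffian temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study planar symplectic ensembles at a general inverse temperature $\beta$. These are two-dimensional Coulomb gases with a mirror along the real line, and they are Pfaffian point processes when $\beta=2$.
We prove that for every $0<\beta\le 2$, every confining potential of class $C^2$ and every bulk point on the real line, all rescaled correlation functions converge locally uniformly to a limit that depends only on $\beta$.
The limiting process is mixing along the real line, number rigid, and satisfies a Poincar\'e inequality.
No integrable structure is used. Instead, an entropy inequality compares a general ensemble with perturbations of a spherical one, and these perturbations are controlled by H\"ormander's estimate in $N$ complex variables.
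\end{abstract}

\maketitle

\section{Introduction}

The local statistics of a random matrix ensemble are expected to depend only on its symmetry and its temperature, whether or not the model can be solved.
We examine this principle for the planar symplectic $\beta$-ensemble $\boldsymbol{\zeta}=\{\zeta_j\}_{j=1}^N$ with law
\begin{equation}\label{Gibbs}
d\PP_N(\boldsymbol{\zeta})=\frac1{Z_N}\prod_{j<k}|\zeta_j-\zeta_k|^\beta|\zeta_j-\bar\zeta_k|^\beta\prod_{j=1}^N|\zeta_j-\bar\zeta_j|^\beta e^{-\frac\beta2NQ(\zeta_j)}\,dA(\zeta_j),\qquad dA:=\tfrac1\pi d^2\zeta .
\end{equation}
Throughout, the potential $Q:\C\to\R$ satisfies
\begin{equation}\label{Q}
Q\in C^2(\C),\qquad Q(\bar\zeta)=Q(\zeta),\qquad \liminf_{|\zeta|\to\infty}\frac{Q(\zeta)}{\log|\zeta|}>4 .
\end{equation}
Each point is repelled by the other points and by all mirror images, so the real line acts as a reflecting wall.
For $\beta=2$ the process is Pfaffian \cite{Ka}. If moreover $Q(\zeta)=|\zeta|^2$, it is the eigenvalue process of the symplectic Ginibre ensemble \cite{Gi,BF}.

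The macroscopic distribution is the equilibrium measure, the probability measure $\mu$ minimising $\iint\log|\zeta-\eta|^{-1}d\mu\,d\mu+\frac12\int Q\,d\mu$. Its support $S$, the droplet, is compact, and $d\mu=\frac12\Delta Q\,1_S\,dA$ with $\Delta:=\pa\bp$, see \cite{ST,HM}.
We call $p$ a \emph{real bulk point} if $p\in\R$ lies in the interior of $S$ and $\Delta Q(p)>0$. At such a point we rescale by
\begin{equation}\label{rescale}
z_j:=\sqrt{N\delta}\,(\zeta_j-p),\qquad \delta:=\tfrac12\Delta Q(p),
\end{equation}
and write $R_{N,k}$ for the $k$-point correlation function of $\{z_j\}$ with respect to $dA$.

For $\beta=2$ and $Q(\zeta)=|\zeta|^2$, it is known \cite{Ka,ABK} that $R_{N,k}$ converges to
\begin{equation}\label{Pf}
\prod_{j=1}^k(\bar z_j-z_j)\operatorname{Pf}\Big[e^{-|z_j|^2-|z_l|^2}
\begin{pmatrix}\kappa(z_j,z_l)&\kappa(z_j,\bar z_l)\\ \kappa(\bar z_j,z_l)&\kappa(\bar z_j,\bar z_l)\end{pmatrix}\Big]_{j,l=1}^k ,
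\end{equation}
where $\kappa$ is the integral of a Wronskian:
\begin{equation}\label{Wr}
\kappa(z,w)=\sqrt\pi\,e^{z^2+w^2}\int_\R(f_wf_z'-f_zf_w')(u)\,du,\qquad f_z(u)=\tfrac12\operatorname{erfc}(\sqrt2(z-u)).
\end{equation}
Byun, Ebke and Seo \cite{BES} found this structure in several further limits, and asked whether it persists for a general potential. Other solvable models are treated in \cite{AEP,BE,BF2,AAL}.
All of these works use skew-orthogonal polynomials, which are unavailable for $\beta\ne2$. This leads to two questions.
\begin{itemize}
\item \textbf{Question 1.} For $\beta\neq2$, do the functions $R_{N,k}$ converge as $N\to\infty$?
\smallskip
\item \textbf{Question 2.} If so, is the limit independent of $Q$ and $p$?
\end{itemize}
We answer both in the affirmative for all $0<\beta\le2$.

\section{Discussions of main results}

\subsection{Universality in the real bulk}

\begin{thm}\label{Thm_univ}\textbf{\textup{(Real bulk scaling limit)}}
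Let $0<\beta\le2$. There is a point process on $\C$ with continuous correlation functions $R_k^{(\beta)}$, depending only on $\beta$, for which the following holds.
For every $Q$ satisfying \eqref{Q} and every real bulk point $p$, the rescaled process \eqref{rescale} converges in law to this process, and for every $k\ge1$,
$$
\lim_{N\to\infty}R_{N,k}(z_1,\dots,z_k)=R_k^{(\beta)}(z_1,\dots,z_k)
$$
locally uniformly on $\C^k$.
\end{thm}

Nothing is assumed about the topology of $S$ or the regularity of its boundary.
To our knowledge, for $\beta\ne2$ even the existence of the limit for $Q(\zeta)=|\zeta|^2$ is new.
At the endpoint $\beta=2$, the Ginibre case identifies $R_k^{(2)}$ with \eqref{Pf}, so the Wronskian form \eqref{Wr} holds at every real bulk point.

The closest earlier results for general $\beta$ concern the gas without a mirror.
Local laws were proved in \cite{BBNY,AS}, and a large deviation principle for spatially averaged local statistics in \cite{LS}.
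Lebl\'e \cite{Le} showed that subsequential bulk limits are translation invariant and number rigid. Boursier and Lebl\'e \cite{BL} recently established the existence of a fluid phase.
The state at a wall is a separate problem. Only about $\sqrt N$ points lie near the real line, so they do not affect the free energy per particle, and a unique bulk state could a priori be compatible with several states at the wall.

\subsection{The limiting process}
The law \eqref{Gibbs} is unchanged when a single point is reflected. Hence nothing is lost by folding the points into the upper half-plane $\HH$. We regard a configuration as the measure $X=\sum\delta_{z_j}$ and write $X(\varphi)=\int\varphi\,dX$.

\begin{thm}\label{Thm_limit}\textbf{\textup{(Structure of the scaling limit)}}
Let $0<\beta\le2$ and let $X$ be the folded limiting process. Let $F=f(X(\varphi_1),\dots,X(\varphi_m))$, where $\varphi_i\in C_c^\infty(\C)$ are real and $f:\R^m\to\R$ is smooth with bounded gradient. Then
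\begin{equation}\label{Poincare}
\Var F\le\frac1{2\beta}\,\E\sum_j|\nabla_{z_j}F|^2 .
\end{equation}
The process is invariant and mixing under real translations. It is number rigid: the number of points in a bounded Borel set is almost surely determined by the points outside it.
\end{thm}

\begin{rmk*}[Origin of the methods]
Plurisubharmonicity was exploited for Coulomb gases with $\beta\le2$ by Berman \cite{Be}. The use of the Vandermonde determinant and of holomorphic functions to obtain a Poincar\'e inequality follows Chafa\"i's work on the complex Ginibre ensemble \cite{Ch}. We observe that the mirror interaction has the right sign for this method.
Our local law combines one-particle estimates in the spirit of \cite{Am,Th} with the non-degeneracy argument for the obstacle problem \cite{Ca}.
Translation invariance is obtained by a Mermin--Wagner argument, as in \cite{Le}.
The decomposition of the logarithm into scales and the averaging over a random domain are classical devices, cf.\ \cite{FL,GS}.
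The main new step is the entropy comparison of Proposition~\ref{Prop_comp}, together with its self-improvement in Lemma~\ref{Lem_coupling}.
\end{rmk*}

\begin{rmk*}[Log-concavity]
For the Gaussian $\beta$-ensemble with $\beta\le2$, Zhang \cite{Zh} derived variance bounds from the theory of Lorentzian polynomials. This requires the pair weight to have at most one positive eigenvalue, which fails for \eqref{Gibbs} when $\beta>1$. Indeed, near the real line the pair weight is $|x-x'|^{2\beta}$. On the points $0,1,2,3$ this traceless matrix has positive determinant as soon as $4^\beta>1+3^\beta$.
\end{rmk*}

\begin{rmk*}[What remains open]
We obtain neither a rate of convergence nor a formula for $R_k^{(\beta)}$ when $\beta<2$. The real edge is not covered, because the proof averages along the real line. The condition $\beta\le2$ is used in an essential way in Lemma~\ref{Lem_Horm}.
\end{rmk*}

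\subsection*{Organisation of the paper}
Section~\ref{Sec_pre} introduces the spherical ensemble and its perturbations. In Section~\ref{Sec_main} we state four propositions and deduce both theorems from them. The first two propositions are proved in Section~\ref{Sec_apriori} and the last two in Section~\ref{Sec_comp}.

\section{Preliminaries}\label{Sec_pre}

We write $\D(u,r)$ for an open disc and $\D:=\D(0,1)$. Convolutions are taken with respect to $d^2z$, and $\log*\nu:=\int\log|\cdot-w|\,d\nu(w)$. For a measure $\nu$ on $\HH$, let $\wh\nu$ be the sum of $\nu$ and its mirror image. Put $\g(z,w):=\log|z-w|+\log|z-\bar w|$.

We use two ensembles on $\HH^N$. Each has density proportional to $e^{-\beta\Ham}$, where
$$
\Ham(X)=\sum_j\big(V(z_j)-\log\im z_j\big)-\sum_{j<k}\g(z_j,z_k).
$$
\begin{itemize}
\item \textbf{Ensemble 1. (General potential)} The choice $V(z)=\frac N2Q(p+z/\sqrt{N\delta})$ gives the folded process \eqref{rescale}. We denote its law by $\PP^Q$.
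\smallskip
\item \textbf{Ensemble 2. (Spherical potential)} The choice $V(z)=(N+\frac2\beta)\log(1+|z|^2/N)$ gives a law $\PP^\circ$, cf.\ \cite{BF2} for $\beta=2$. Its density with respect to spherical area is a product of chordal distances between the points $z_j/\sqrt N$ and their mirror images. Hence, in the variables $w_j=(i\sqrt N-z_j)/(i\sqrt N+z_j)\in\D$, it is proportional to
\begin{equation}\label{disc}
\prod_{j<k}|w_j-w_k|^\beta|1-w_j\bar w_k|^\beta\prod_j\frac{(1-|w_j|^2)^\beta}{(1+|w_j|^2)^{\beta N+2}} .
\end{equation}
\end{itemize}
In both cases there are $r_0>0$ and quadratic polynomials $h_N(z)$ such that, for large $N$,
\begin{equation}\label{V}
\tfrac12\le\Delta V\le2\quad\text{on }\D(0,r_0\sqrt N),\qquad V=|z|^2+\re h_N+o(1)\quad\text{in }C^2_{\rm loc}(\C).
\end{equation}
We take $r_0$ so small that, for Ensemble 1, this disc lies in the rescaled droplet.

The density \eqref{disc} is rotation invariant. Let $\theta_x$ denote the rotation $w\mapsto e^{-2ix/\sqrt N}w$ written in the variable $z$. It has period $\pi\sqrt N$ in $x$, and $\theta_xz\to z-x$ locally uniformly in $(x,z)$ as $N\to\infty$.

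For $\ell\ge1$, let $\FF_\ell$ be the class of real functions $F$ of finite configurations in $\overline\HH$ which depend only on the points in $\D(0,\ell)$, are smooth in the positions of the points, and satisfy
\begin{equation}\label{F}
|F|\le\ell^2,\quad |F(X+\delta_z)-F(X)|\le1,\quad \sum_j|\pa_jF|^2\le\ell^2,\quad \sum_{j,k}\pa_j\bp_kF\,\xi_j\bar\xi_k\le\sum_j|\xi_j|^2
\end{equation}
for all complex vectors $\xi$. For $F\in\FF_\ell$ and $0\le t\le1$, define the \emph{tilted spherical ensemble} by
$$
G_F(X):=\frac1\ell\int_0^{\pi\sqrt N}F(\theta_xX)\,dx,\qquad d\PP^{t,F}\propto e^{tG_F}\,d\PP^\circ .
$$
It is again rotation invariant. For large $N$, a given point is mapped into $\D(0,\ell)$ only for $x$ in a set of length at most $C\ell$, and $|dz/dw|^2\le CN$ on $\D(0,\ell)$. By \eqref{F} and the Cauchy--Schwarz inequality, with derivatives taken in the variables $w_j$,
\begin{equation}\label{G}
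|G_F(X+\delta_z)-G_F(X)|\le C,\quad \sum_j|\pa_jG_F|^2\le C\ell N^{3/2},\quad \sum_{j,k}\pa_j\bp_kG_F\,\xi_j\bar\xi_k\le CN\sum_j|\xi_j|^2 .
\end{equation}

The potential and the charge of a configuration are
$$
U:=V-\log*\wh X,\qquad \sigma:=X-\varrho,\qquad\text{where }\varrho:=2\cdot1_\HH\,dA .
$$
Note that $U(\bar z)=U(z)$ and $\Delta U=\Delta V-\frac\pi2\wh X$.
A \emph{test function at $(u,s)$} is a function $f\in C^2(\overline\HH)$ that vanishes outside $\D(u,s)$ and satisfies $|D^af|\le s^{-a}$ for $a=0,1,2$. For a signed measure $\tau$ on $\HH$, let $\DD_\tau(u,s)$ be the supremum of $|\tau(f)|$ over all such $f$. Set
$$
\SL(\tau):=\frac1L\int_0^{3L}\log\Big(\frac{9L}r\Big)\int_{\D(0,6L)}\DD_\tau(v,r)^2\,d^2v\,\frac{dr}{r^2}.
$$

We also split the logarithm into scales. Fix a smooth radial $\chi\ge0$ supported in $\D$ with $\int\chi^2\,d^2z=1$. Put $\chi_{u,s}(z):=\chi((z-u)/s)$ and
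$$
\kk_s(z-w):=\int_\C\chi_{u,s}(z)\chi_{u,s}(w)\frac{d^2u}{s^2}=(\chi*\chi)\Big(\frac{z-w}s\Big),\qquad \kk_{<T}:=\int_0^T\kk_s\frac{ds}s .
$$
Since $\chi*\chi$ is smooth, radial and equal to $1$ at the origin, the function $\kk_{<T}(z)+\log|z|$ is smooth and radial. It equals $\log|z|$ for $|z|\ge2T$. Therefore
\begin{equation}\label{split}
-\log|\cdot|=\kk_{<T}-\log*\psi_T,\qquad \psi_T=T^{-2}\psi_1(\cdot/T),
\end{equation}
where $\psi_1$ is smooth, radial, supported in $\overline{\D(0,2)}$ and of integral $1$.

Finally, we fix some conventions. Constants $C,c>0$ depend only on $\beta$, $Q$ and $p$. The general ensemble has $N$ points, and when it is compared with a spherical ensemble the latter may have a different number $N'$ of points. The expressions ``$o(1)$'' and ``for large $N$'' refer to $\min(N,N')\to\infty$ with all lengths and $t$ fixed. They are uniform in $F\in\FF_\ell$, in the choice of couplings, and in locations and radii ranging over bounded sets.

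\section{Scaling limits in the real bulk}\label{Sec_main}

\subsection{Strategy of the proof: comparison with tilted spherical ensembles}

The first two propositions are a priori estimates.

\begin{prop}\label{Prop_local}\textup{(Local law)}
Let $X$ have law $\PP^Q$ or $\PP^{t,F}$. For $u\in\C$, $s\ge1$ and large $N$, there are random variables $m$ and $\KK=\KK(u,s)\ge1$ with $\|\KK\|_{L^q}\le C_q\log(2s)$ for every $q<\infty$, such that for all $v\in\D(u,s)$,
$$
\wh X(\D(v,1))\le\KK,\qquad \int_{\D(v,1)}|U-m|\,d^2z\le\KK,\qquad \DD_\sigma(u,s)\le\KK .
$$
\end{prop}

Let $\tau$ be $\sigma$, or the difference $X_0-X_1$ of two such configurations under any coupling. Then
\begin{equation}\label{apriori}
\E\int_{\D(0,6L)}\DD_\tau(v,r)^2\,d^2v\le
\begin{cases}CL^2r^2,&r\le1,\\ CL^2\log^2(2r),&r\ge1.\end{cases}
\end{equation}
For $r\le1$ this follows from $\DD_\tau(v,r)\le|\tau|(\D(v,r))$ and Fubini's theorem. In particular, $\E\SL(\tau)\le CL\log L$ for $L\ge2$.

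\begin{prop}\label{Prop_trans}\textup{(Translation invariance)}
For $F\in\FF_\ell$ and real $x$ in a bounded set,
$$\E^QF(X-x)=\E^QF(X)+o(1).$$
\end{prop}

The third proposition says that the spherical ensemble responds mildly to a tilt.

\begin{prop}\label{Prop_resp}\textup{(Bounded response)}
There is $t_0=t_0(\beta)\in(0,1]$ such that for $F\in\FF_\ell$, $F'\in\FF_{\ell'}$, $0\le t\le t_0$ and large $N$,
$$
|\E^{t,F}F'-\E^\circ F'|\le Ct\,\ell^{1/2}\ell'^{\,3/2}.
$$
\end{prop}

The fourth says that tilting by $F$ raises the mean of $F$ above its mean for any potential, up to an error coming from the boundary of a disc of radius $L$.

\begin{prop}\label{Prop_comp}\textup{(Comparison inequality)}
Let $F\in\FF_\ell$, $0<t\le t_0$ and $L\ge10\ell$. For any coupling $(X_0,X_1)$ of $\PP^Q$ and $\PP^{t,F}$,
$$
\E^QF-\E^{t,F}F\le\frac{C\ell\log^CL}{t}\Big(\frac{1+\E\SL(X_0-X_1)}{L}\Big)^{1/2}+\frac{C\ell^3}L+o(1).
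$$
\end{prop}

For an arbitrary coupling the right-hand side does not tend to zero as $L\to\infty$. This is as it should be, because the wall and the boundary of the disc have comparable lengths. We therefore use the inequality twice. The first application, to observables on a large disc, produces a coupling under which most points of the two ensembles nearly agree. With this coupling the boundary error becomes small.

\subsection{Construction of the coupling}

\begin{lem}\label{Lem_coupling}
Let $F_*\in\FF_{\ell_*}$ and $0<t_*\le t_0$. If $L$ is large in terms of $\ell_*$, then for large $N$ there is a coupling of $\PP^Q$ and $\PP^{t_*,F_*}$ with
$$
\E\SL(X_0-X_1)\le CL^{49/50}\log^CL .
$$
\end{lem}

\begin{proof}
Put $\ell=10L$ and let $F\in\FF_\ell$. Apply Proposition~\ref{Prop_comp} with radius $\ell^2$, with $t=\ell^{-1/2}$, and with the independent coupling. By \eqref{apriori}, this gives $\E^QF-\E^{t,F}F\le C\ell^{3/2}\log^C\ell$. Proposition~\ref{Prop_resp} bounds $|\E^{t,F}F-\E^\circ F|$ by $C\ell^{3/2}$, and $|\E^{t_*,F_*}F-\E^\circ F|$ by $C\ell_*^{1/2}\ell^{3/2}$. Hence
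\begin{equation}\label{dual}
\E^QF-\E^{t_*,F_*}F\le CL^{3/2}\log^CL\qquad\text{for all }F\in\FF_\ell .
\end{equation}

We turn \eqref{dual} into a coupling by duality. Let $\varepsilon=L^{-1/25}$. Take a smooth partition of unity $\varphi_a(z)=\varphi((z-a)/\varepsilon)$, $a\in\varepsilon\mathbb Z^2$, with $\varphi\ge0$ supported in $\D(0,2)$. Let $\mathcal A$ be the set of $a$ with $|a|\le\ell-1$, so that $|\mathcal A|\le CL^2\varepsilon^{-2}$. Define
$$
\Psi(X):=(\Psi_a(X))_{a\in\mathcal A}\in[0,1]^{\mathcal A},\qquad \Psi_a(X):=\frac1{1+X(\varphi_a)} .
$$
Since $\varphi$ is non-negative with bounded second derivatives, $|\nabla\varphi_a|^2\le C\varepsilon^{-2}\varphi_a$. It follows that
\begin{equation}\label{Psi}
\Big|\sum_j\xi_j\pa_j\Psi_a\Big|^2+\Big|\sum_{j,k}\pa_j\bp_k\Psi_a\,\xi_j\bar\xi_k\Big|\le C\varepsilon^{-2}\sum_{j:\,|z_j-a|\le2\varepsilon}|\xi_j|^2 .
\end{equation}

Let $\mathcal C:=|\Psi(X_0)-\Psi(X_1)|^2$, with the Euclidean norm, and choose a coupling that minimises $\E\mathcal C$. By Kantorovich duality \cite[Theorem 5.10]{Vi}, there is a bounded function $f^*$ on the cube such that
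$$
\E\mathcal C=\E f(\Psi(X_0))+\E f^*(\Psi(X_1)),\qquad f(y):=\inf_{y'\in[0,1]^{\mathcal A}}\big(|y-y'|^2-f^*(y')\big).
$$
Taking $y'=y$ shows that $f^*\le-f$. Thus $\E\mathcal C\le\E f(\Psi(X_0))-\E f(\Psi(X_1))$.

The function $f(y)-|y|^2$ is concave, and $f$ is $4$-Lipschitz in each coordinate on $[-1,2]^{\mathcal A}$. After a mollification, which changes $f$ by as little as we wish, we may assume that $f$ is smooth near the cube, with $|\pa_af|\le4$ and Hessian at most $2I$. The supports of the $\varphi_a$ have bounded overlap. So \eqref{Psi} and the chain rule show that $c\varepsilon^2(f(\Psi)-f(0))\in\FF_\ell$ for a small constant $c$. By \eqref{dual},
\begin{equation}\label{cost}
\E\mathcal C\le C\varepsilon^{-2}L^{3/2}\log^CL .
\end{equation}

Let $\tau=X_0-X_1$, and let $\KK$ be the sum of the variables $\KK(0,\ell)$ of the two configurations. Then $|\tau(\varphi_a)|\le4\KK^2|\Psi_a(X_0)-\Psi_a(X_1)|$.
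Suppose that $L^{-1/50}\le r\le L^{1/50}$ and $|v|\le6L$. A test function at $(v,r)$ differs by $O(\varepsilon/r)$ from a combination of the $\varphi_a$, $|a-v|\le3r$, with coefficients bounded by $1$. Therefore
$$
\DD_\tau(v,r)\le4\KK^2\sum_{|a-v|\le3r}|\Psi_a(X_0)-\Psi_a(X_1)|+C\frac\varepsilon r(1+r)^2\KK .
$$
Squaring and integrating, we get
$$
\int_{\D(0,6L)}\DD_\tau(v,r)^2\,d^2v\le Cr^4\varepsilon^{-2}\KK^4\mathcal C+CL^2\varepsilon^2r^{-2}(1+r)^4\KK^2 .
$$
Since $\mathcal C\le|\mathcal A|$, the Cauchy--Schwarz inequality and \eqref{cost} give $\E[\KK^4\mathcal C]\le C\varepsilon^{-2}L^{7/4}\log^CL$. So this range of $r$ contributes at most
$$
CL\cdot L^{3/50}\big(\varepsilon^{-4}L^{-1/4}+\varepsilon^2\big)\log^CL\le CL^{49/50}\log^CL
$$
to $\E\SL(\tau)$. By \eqref{apriori}, the ranges $r<L^{-1/50}$ and $r>L^{1/50}$ obey the same bound.
\end{proof}

\subsection{Proofs of the theorems}

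\begin{proof}[Proof of Theorem~\ref{Thm_univ}]
Let $F\in\FF_\ell$ and $0<t\le t_0$. Use the coupling of Lemma~\ref{Lem_coupling} in Proposition~\ref{Prop_comp}, and then apply Proposition~\ref{Prop_resp}. For large $L$ we obtain
$$
\limsup_{N,N'\to\infty}(\E^QF-\E^\circ F)\le\frac{C\ell}tL^{-1/100}\log^CL+\frac{C\ell^3}L+Ct\ell^2 .
$$
Letting $L\to\infty$ and then $t\to0$ shows that the left-hand side is at most $0$.

If $0\le\varphi\in C_c^\infty(\C)$, then $|\nabla\varphi|^2\le C_\varphi\varphi$. Hence both functions $\pm a\,e^{-X(\varphi)}$ belong to $\FF_\ell$ when $a$ is small and $\ell$ is large. It follows that
$$
\E^Qe^{-X(\varphi)}-\E^\circ e^{-X(\varphi)}\to0
$$
as $N$ and $N'$ tend to infinity independently. So both expectations converge to one limit, which does not depend on $Q$ or $p$.
By Proposition~\ref{Prop_local}, local point counts have bounded moments of all orders. Therefore both ensembles converge in law to the same point process on $\overline\HH$, and their factorial moment measures converge vaguely. Reflecting each point independently with probability $\frac12$ gives the same conclusions for the unfolded process.

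It remains to prove equicontinuity. By \eqref{V}, for $\boldsymbol z\in\C^k$ we can write
$$
R_{N,k}(\boldsymbol z)=\Pi_N(\boldsymbol z)\int|P_\eta(\boldsymbol z)|^\beta\,d\pi_N(\eta),\qquad
P_\eta(\boldsymbol z)=\prod_{i=1}^ke^{-h_N(z_i)}\prod_{l=k+1}^N(z_i-\eta_l)(z_i-\bar\eta_l),
$$
where $\pi_N$ is a positive measure and, locally uniformly,
$$
\Pi_N(\boldsymbol z)=\prod_{i<j}|z_i-z_j|^\beta|z_i-\bar z_j|^\beta\prod_i|z_i-\bar z_i|^\beta e^{-\beta|z_i|^2+o(1)} .
$$
The function $\log\Pi_N$ is bounded in $L^1_{\rm loc}$. For an entire function $P$, the sub-mean value property of $\log|P|$ and Jensen's inequality therefore give
$$
|P(\boldsymbol z)|^\beta\le C(\boldsymbol z)\int_{\boldsymbol z+\D^k}|P|^\beta\,\Pi_N ,
$$
with $C(\boldsymbol z)$ locally bounded. By Cauchy's estimate, the H\"older norm of $|P|^\beta$ of order $\min(\beta,1)$ on a compact set is bounded by a constant times the integral of $|P|^\beta\Pi_N$ over a larger compact set.
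Integrate this in $\eta$. Since $R_{N,k}$ is bounded in $L^1_{\rm loc}$, the functions $R_{N,k}/\Pi_N$ are locally bounded and equicontinuous. Together with vague convergence, this proves locally uniform convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm_limit}]
Lemma~\ref{Lem_Horm} below gives $\Var^\circ F\le\frac8{\beta N}\E^\circ\sum_j|\pa_{w_j}F|^2$. On bounded sets $|dz/dw|^2=\frac N4(1+o(1))$, and $|\pa_{z_j}F|^2=\frac14|\nabla_{z_j}F|^2$. The moment bounds of Proposition~\ref{Prop_local} allow us to pass to the limit, which gives \eqref{Poincare}.

Invariance under real translations follows from Proposition~\ref{Prop_trans} applied to Laplace functionals.
For $a\in C_c(\R)$, approximation by Riemann sums and \eqref{Poincare} give
$$
\Var\int a(x)F(X-x)\,dx\le C_F\int a(x)^2\,dx .
$$
So the spectral measure of $F-\E F$ is absolutely continuous. Such $F$ are dense in $L^2$, and the Riemann--Lebesgue lemma gives mixing.

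Finally, let $\varphi$ be a smooth logarithmic cutoff equal to $1$ on a given bounded set $B$. The expected number of points in a unit square is uniformly bounded, so \eqref{Poincare} makes $\Var X(\varphi)$ arbitrarily small. Thus $X(B)$ is an $L^2$ limit of the variables $\E X(\varphi)-X(\varphi1_{B^c})$, which depend only on the points outside $B$. This is the rigidity criterion of \cite{GP}.
\end{proof}

\section{The local law and translation invariance}\label{Sec_apriori}

\subsection{The local law}
Fix a smooth radial probability density $\phi$ supported in $\D$. Put $U':=U*\phi$ and $U'':=U'*\phi$. By symmetry we may assume $\im u\ge0$. Let
$$
\omega(r):=\osc_{\D(u,r)}U'' .
$$
Testing $\Delta U''$ against a smooth cutoff gives, for $r\ge1$ and within the disc in \eqref{V},
\begin{equation}\label{count}
\wh X(\D(v,r))\le C\big(r^2+\osc_{\D(v,3r/2+2)}U''\big).
\end{equation}
We need a rough bound on $\omega$ at the macroscopic scale and a step from one scale to the next.

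\begin{lem}\label{Lem_macro}
If $\D(u,r+2)\subset\D(0,r_0\sqrt N)$, then $\PP(\omega(r)>y)\le\exp(CN\log N-cy^2/\log N)$ for $y>0$.
\end{lem}

\begin{proof}
For Ensemble 1, let $\nu$ be the image of $2N\mu$ under \eqref{rescale}. For Ensemble 2, let $d\nu=2(1+|z|^2/N)^{-2}dA$. In both cases $\nu$ is symmetric, with mass $2N$ and bounded density, and
$$V=\log*\nu+\mathfrak q+\text{const},\qquad \mathfrak q\ge0 .$$
In the first case $\mathfrak q$ vanishes on the support of $\nu$, by Frostman's conditions \cite{ST}. In the second case $\mathfrak q=\frac2\beta\log(1+|z|^2/N)$.

Let $\mathcal E(\tau)=-\iint\log|z-w|\,d\tau\,d\tau$. This quadratic form is non-negative on measures of total mass zero. Write $\mathcal E_{\ne}$ for the same integral with the diagonal removed. Up to an additive constant,
$$
\Ham=\tfrac14\mathcal E_{\neq}(\wh X-\nu)+\sum_j\big(\mathfrak q(z_j)-\tfrac12\log\im z_j\big).
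$$
Apply Jensen's inequality with independent points of law $1_\HH\nu/N$. This shows that, with the above normalisation, the partition function is at least $N^{-CN}$. A tilt changes the density by a factor at most $e^{CN}$, by \eqref{G}. Moreover, $\int_\HH e^{-\beta\mathfrak q}(\im z)^{\beta/2}d^2z\le N^C$.

Since $\log*\phi*\phi\ge\log$ and $\nu$ has bounded density, we have $\mathcal E_{\ne}(\wh X-\nu)\ge\mathcal E(\wh X*\phi-\nu)-CN$. Hence
$$
\PP\big(\mathcal E(\wh X*\phi-\nu)>\lambda\big)\le\exp(CN\log N-\beta\lambda/4).
$$
For $z,z'\in\D(u,r)$, the difference $U''(z)-U''(z')$ is, up to $O(1)$, the mutual energy of $\wh X*\phi-\nu$ and $\phi(\cdot-z)-\phi(\cdot-z')$. The latter has energy at most $C\log N$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{lem}\label{Lem_step}
For $200\le r\le r_0\sqrt N/2$ and $y>0$,
$$\PP\big(\omega(r/4)>y,\ \omega(r)\le r^2/50\big)\le Cr^Ce^{-cy}.$$
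\end{lem}

\begin{proof}
Let $B=\D(u,r/2)$, $B'=\D(u,r/2+1)$ and $m=\inf_BU'$. Call a point $z_j\in B$ \emph{bad} if $U'(z_j)>m+y$. We first show that bad points are rare.

Condition on all points other than $z_j$. The function $U^j:=U+\g(\cdot,z_j)$ does not depend on $z_j$. By \eqref{G}, the conditional density of $z_j$ is proportional to $(\im z)^\beta e^{-\beta U^j(z)+O(1)}$. Put $m^j=\inf_BU^j*\phi$ and $\lambda=\log(2+\im u)$.

Jensen's inequality, with weight $\phi$ centred at a minimum point of $U^j*\phi$ on $\overline B$, shows that this density gives $B'\cap\HH$ mass at least $cr^{-C}e^{\beta(\lambda-m^j)}$.
On the other hand, if $z_j\in B$, then $U^j*\phi=U'+\lambda+O(\log r)$ on $B$. Also $U^j\ge U^j*\phi-C$, because $\Delta U^j\le2$. So if $z_j$ is bad, then $U^j(z_j)\ge m^j+y-C\log r$. The bad positions therefore have mass at most $Cr^Ce^{\beta(\lambda-m^j-y)}$.

The count $X(B')$ does not change as $z_j$ moves within $B'$. Thus, for every $M$,
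$$
\sum_j\PP\big(z_j\text{ bad},\,X(B')\le M\big)\le Cr^Ce^{-\beta y}\sum_j\PP\big(z_j\in B',\,X(B')\le M\big)\le CMr^Ce^{-\beta y}.
$$
If $\omega(r)\le r^2/50$, then $X(B')\le Cr^2$ by \eqref{count}. So the probability that $\omega(r)\le r^2/50$ and some point is bad is at most $Cr^Ce^{-\beta y}$.

Now suppose that $\omega(r)\le r^2/50$ and no point is bad. Since $\im u\ge0$ and $U'$ is symmetric, $U'\le m+y$ at every point of $\wh X$ in $B$. We have $U'\ge m$ on $B$ and $\Delta U'\le2$. So the mean of $U'-m$ over $\D(w,3)$ is at most $y+C$ for each point $w$ of $\wh X$ in $\D(u,r/2-3)$. Consequently
$$
U''\le m+y'\quad\text{on }\D(w,2),\qquad y':=C(y+1).
$$
We take the constant so large that also $\inf_BU''\le m+y'$.

The open set $\mathcal O=\{z\in\D(u,r/2-5):U''(z)>m+y'\}$ thus lies at distance at least $2$ from $\wh X$, and $\Delta U''\ge\frac12$ on it. Suppose that $z_0\in\mathcal O\cap\D(u,r/4)$. The function
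$$U''(z)-m-y'-\tfrac12|z-z_0|^2$$
is subharmonic on $\mathcal O$, positive at $z_0$, and non-positive on $\pa\mathcal O\cap\D(z_0,r/5)$. It must be positive somewhere on $\pa\D(z_0,r/5)$. This forces $\omega(r)>r^2/50$, a contradiction.
Hence $m\le U''\le m+y'$ on $\D(u,r/4)$, that is, $\omega(r/4)\le C(y+1)$. Renaming $y$ gives the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_local}]
Let $r\ge200$. Put $r_i=4^ir$, $y_0=y$, and $y_i=\max(y,r_i^2/50)$ for $i\ge1$. Since $\omega$ is increasing, Lemma~\ref{Lem_step} gives
$$
\PP(\omega(r_i)>y_i)\le Cr_i^Ce^{-cy_i}+\PP(\omega(r_{i+1})>y_{i+1}).
$$
Iterate until $r_i$ is of order $\sqrt N$. Then $y_i\ge cN$, and Lemma~\ref{Lem_macro} bounds the last term by $e^{-y}$. We obtain $\PP(\omega(r)>y)\le Cr^Ce^{-cy}$. Hence $\|\omega(r)\|_{L^q}\le C_q\log(2r)$ for all $r\ge1$.

Take $\KK=C(1+\omega(s+7))$ and $m=U''(u)$. The bound on point counts is \eqref{count}.
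Up to $O(1)$, the difference $U-U''$ is the sum over the points $w$ of $\wh X$ of the functions $(\log*\phi*\phi-\log)(\cdot-w)$. These are supported in $\overline{\D(w,2)}$ and have only a logarithmic singularity. So the integral of $|U-m|$ over a unit disc centred in $\D(u,s)$ is at most $C(1+\omega(s+7))$, and so is its integral over the real segment in that disc.

Let $f$ be a test function at $(u,s)$, and $\tilde f$ its even extension to $\C$. Then $\Delta\tilde f$ is the sum of a density $O(s^{-2})$ and a measure on $\R$ with density $O(s^{-1})$. For large $N$ we have $|\Delta V-1|\le s^{-2}$ on the support of $\tilde f$. Therefore
$$
2\sigma(f)=-\frac2\pi\int(U-m)\,\Delta\tilde f+O(1),
$$
which gives the last bound.
\end{proof}

\subsection{Translation invariance}

\begin{proof}[Proof of Proposition~\ref{Prop_trans}]
Let $\eta$ be smooth and radial, equal to $1$ on $\D$ and supported in $\D(0,2)$. With $z=x+iy$, put
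$$
\xi:=(\pa_y(y\eta),-\pa_x(y\eta)),\qquad \xi_r(z):=\xi(z/r).
$$
The field $\xi_r$ equals $(1,0)$ on $\D(0,r)$. Its flow preserves area and commutes with complex conjugation.
Let $\mathcal D_r$ denote differentiation along this flow, acting on all variables at once, and set $\WW_r:=\beta\mathcal D_r\Ham$.
Since $\xi_r$ is Lipschitz, the derivatives of $\Ham$ along these flows have no singularities. A change of variables gives, under $\PP^Q$,
\begin{equation}\label{Ward}
\E\,\mathcal D_rF=\E[F\WW_r],\qquad \E[\WW_r\WW_{r'}]=\beta\,\E\,\mathcal D_r\mathcal D_{r'}\Ham .
\end{equation}
We claim that for $r\ge4$,
\begin{equation}\label{orth}
\limsup_{N}\E\WW_r^2\le C,\qquad \limsup_N|\E[\WW_r\WW_{r'}]|\le C/r'\quad\text{if }r'\ge8r .
\end{equation}
Granting this, the average $\overline\WW=M^{-1}\sum_{i=1}^M\WW_{8^ir}$ satisfies $\limsup_N\E\overline\WW^2\le C/M$. Choose $r$ larger than $\ell+|x|$ for all the real shifts $x$ under consideration. Then \eqref{Ward} gives
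$$
\Big|\frac d{dx}\E F(X-x)\Big|=\big|\E[F(X-x)\overline\WW]\big|\le\ell^2\|\overline\WW\|_{L^2}.
$$
As $M$ is arbitrary, the proposition follows.

To prove \eqref{orth}, let $r'=r$ or $r'\ge8r$, and take $T\gg r'$. By \eqref{split}, up to a constant, $\Ham=\Ham_1+\Ham_2+\Ham_3$ with
\begin{gather*}
\Ham_1=-\tfrac12\sum_j\log\im z_j,\qquad \Ham_2=\sum_jV(z_j)-\tfrac14\iint(\log*\psi_T)(z-w)\,d\wh X\,d\wh X,\\
\Ham_3=\tfrac14\iint_{z\ne w}\kk_{<T}(z-w)\,d\wh X\,d\wh X .
\end{gather*}

We have $\mathcal D_{r'}\log y=-(\pa_x\eta)(z/r')/r'$. So $\mathcal D_r\mathcal D_{r'}\Ham_1$ vanishes if $r'\ge8r$, and is bounded by $Cr^{-2}X(\D(0,2r))$ if $r'=r$.

The gradient of $\Ham_2$ in $z_j$ is $\nabla(V-V*\psi_T+U*\psi_T)(z_j)$. By \eqref{V}, the function $V-V*\psi_T$ is a constant plus $o(1)$ in $C^2_{\rm loc}$. On $\D(0,2r')$, the first two derivatives of $U*\psi_T$ are $O(\KK(0,3T)/T)$. The mixed derivatives of $\Ham_2$ coming from the kernel are $O(T^{-2})$. Hence $\E\,\mathcal D_r\mathcal D_{r'}\Ham_2\to0$ as $N\to\infty$ and then $T\to\infty$.

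For $\Ham_3$ we need bounds that are uniform in $T$. Put
\begin{align*}
J_s(z,w):=\mathcal D_r\mathcal D_{r'}\kk_s(z-w)&=D^2\kk_s(z-w)\big[\xi_r(z)-\xi_r(w),\,\xi_{r'}(z)-\xi_{r'}(w)\big]\\
&\quad+D\kk_s(z-w)\big[(\xi_r\cdot\nabla\xi_{r'})(z)-(\xi_r\cdot\nabla\xi_{r'})(w)\big].
\end{align*}
Since the flows preserve area, $J_s$ has integral zero in each variable. So in $\mathcal D_r\mathcal D_{r'}\Ham_3$ we may replace $\wh X$ by $\wh\sigma$ in both variables. We distinguish three ranges of $s$. In the first two, we apply the bound on $\DD_\sigma$ to one variable after the other.

Let $s\ge r'/4$. Then $J_s$ is a sum of boundedly many terms of size $O(1/(r's))$. In each variable, each term is a multiple of a test function at $(0,2r)$, $(0,2r')$ or $(0,10s)$. Thus $\E|\iint J_s\,d\wh\sigma\,d\wh\sigma|\le C\log^2(2s)/(r's)$. The integral of this against $ds/s$ is at most $C/r'$.
If $r'\ge8r$, then $J_s=0$ for $s<r'/4$, and the second bound in \eqref{orth} is proved.

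Let $r'=r$ and $1\le s\le r/4$. Then $J_s$ is supported in $\{|z-w|\le2s,\ |z|\le3r\}$, and $|D_z^aD_w^bJ_s|\le Cr^{-2}s^{-a-b}$ for $a,b\le2$. A smooth partition into $O(r^2/s^2)$ discs of radius $s$ gives $\E|\iint J_s\,d\wh\sigma\,d\wh\sigma|\le Cs^{-2}\log^2(2s)$. This is integrable against $ds/s$.

The scales $s\le1$ together give the kernel $\mathcal D_r^2\kk_{<1}(z-w)$. Since $|D^a\kk_{<1}(z)|\le C|z|^{-a}$ for $a=1,2$, it is bounded by $Cr^{-2}$. It is supported in $\{|z-w|\le2,\ |z|\le3r\}$. By the bound on point counts, its contribution is $O(1)$. This proves \eqref{orth}.
\end{proof}

\section{Bounded response and the comparison inequality}\label{Sec_comp}

\subsection{The spherical ensemble}
We use H\"ormander's theorem \cite[Theorem 2.2.1$'$]{Ho} in the following form. Suppose that $\Phi-a\sum|w_j|^2$ is plurisubharmonic on $\D^N$ for a constant $a>0$. Let $f=\sum f_j\,d\bar w_j$ be a $\bp$-closed form with $\int\sum|f_j|^2e^{-\Phi}<\infty$. Then the equation $\bp u=f$ has a solution with
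\begin{equation}\label{Hormander}
\int|u|^2e^{-\Phi}\le\frac1a\int\sum_j|f_j|^2e^{-\Phi}.
\end{equation}

\begin{lem}\label{Lem_Horm}
Let $0<\beta\le2$. Let $H$ be a real, smooth, symmetric function on $\D^N$ with bounded gradient. Then
$$
\Var^\circ H\le\frac8{\beta N}\,\E^\circ\sum_j|\pa_{w_j}H|^2 .
$$
If $H$ is also rotation invariant, the same inequality holds for $\PP^{t,F}$ whenever $0\le t\le t_0(\beta)$.
\end{lem}

\begin{proof}
Let $\mathcal V=\prod_{j<k}(w_j-w_k)$. By \eqref{disc}, the density of $\PP^{t,F}$ is proportional to $|\mathcal V|^2e^{-\Phi}$, where
$$
\Phi=(2-\beta)\log|\mathcal V|-\frac\beta2\sum_{j,k}\log|1-w_j\bar w_k|-\frac\beta2\sum_j\log(1-|w_j|^2)+(\beta N+2)\sum_j\log(1+|w_j|^2)-tG_F .
$$
The first term is plurisubharmonic because $\beta\le2$. So is the third. So is the mirror term, because
$$
-\sum_{j,k}\log|1-w_j\bar w_k|=\sum_{n\ge1}\frac1n\Big|\sum_jw_j^n\Big|^2 .
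$$
On $\D$ we have $\Delta\log(1+|w|^2)\ge\frac14$. So \eqref{Hormander} applies with $a=\beta N/4$ when $t=0$. By \eqref{G}, it applies with $a=\beta N/8$ when $t\le t_0$ and $t_0$ is small.

Solve $\bp u=\mathcal V\,\bp H$. The right-hand side is antisymmetric and $\Phi$ is symmetric, so we may antisymmetrise $u$ without increasing its norm. Then $\mathcal VH-u$ is holomorphic and antisymmetric, hence equal to $\mathcal Vh$ with $h$ holomorphic. Thus
\begin{equation}\label{dist}
\E|H-h|^2\le\frac1a\,\E\sum_j|\pa_{w_j}H|^2 .
\end{equation}
The measure is rotation invariant, and the rotational average of $h$ is the constant $h(0)$. If $H$ is rotation invariant, Jensen's inequality gives $\Var H\le\E|H-h(0)|^2\le\E|H-h|^2$. This proves the second assertion.

For the first assertion, put $H_0=H-\E H$ and $h_0=h-\E h$. Averaging over rotations gives $h_0(0)=0$ and $\E h_0^2=0$. So $\E(\re h_0)^2=\E(\im h_0)^2$, and
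$$
\E|H-h|^2\ge\E(H_0-\re h_0)^2+\E(\re h_0)^2\ge\tfrac12\Var H .
$$
Now use \eqref{dist} with $a=\beta N/4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop_resp}]
By rotation invariance, $\E^{t,F}G_{F'}=\pi\sqrt N\,\E^{t,F}F'/\ell'$. The derivative of the left-hand side in $t$ is the covariance of $G_F$ and $G_{F'}$. By Lemma~\ref{Lem_Horm} and \eqref{G}, its modulus is at most $C\sqrt{\ell\ell'N}$. Integrating in $t$ gives the result.
\end{proof}

\subsection{Cutting along a random circle}
Fix $L\ge10$ and $T:=L^4$. Let $b$ be uniformly distributed in $\D(0,L/2)$, independently of the ensembles, and put
$$
\Omega:=\D(b,L)\cap\HH .
$$
The random centre prevents the charge from accumulating coherently along the circle.

Let $\chi^+_{u,s}(z):=\chi_{u,s}(z)+\chi_{u,s}(\bar z)$. For $u\in\HH$, this is a bounded multiple of a test function at $(u,s)$. For a signed measure $\tau$ on $\HH$, define
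$$
\|\tau\|^2:=\int_0^T\int_{\mathcal N_s}\tau(\chi^+_{u,s})^2\,\frac{d^2u}{s^2}\frac{ds}s,\qquad \mathcal N_s:=\{u\in\HH:\ ||u-b|-L|<s\}.
$$
Suppose that $\tau$ is carried by $\Omega$ and $\tau'$ by $\HH\setminus\Omega$. Then $\tau(\chi^+_{u,s})\tau'(\chi^+_{u,s})=0$ for $u\in\HH\setminus\mathcal N_s$. Hence
\begin{equation}\label{CS}
\big|\tau(\kk_{<T}*\wh{\tau'})\big|=\Big|\int_0^T\int_\HH\tau(\chi^+_{u,s})\tau'(\chi^+_{u,s})\frac{d^2u}{s^2}\frac{ds}s\Big|\le\|\tau\|\,\|\tau'\| .
\end{equation}

\begin{lem}\label{Lem_flux}
Let $\tau$ be as in \eqref{apriori}, and independent of $b$. Then for large $N$,
$$
\E\big[\|1_\Omega\tau\|^2+\|1_{\HH\setminus\Omega}\tau\|^2+\tau(\Omega)^2\big]\le C\log L\,\big(\E\SL(\tau)+\log^2L\big).
$$
\end{lem}

\begin{proof}
Fix $\tau$, and write $\E_b$ for the average over $b$. Let $f$ be a test function at $(u,s)$ with $s\le3L$. Let $E$ be the event $||u-b|-L|<s$, which has probability at most $Cs/L$. We claim that
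\begin{equation}\label{flux}
\E_b\big[1_E\,\tau(1_\Omega f)^2\big]\le\frac CL\Big(s\,\DD_\tau(u,s)^2+\int_0^s\int_{\D(u,2s)}\DD_\tau(v,r)^2\,d^2v\,\frac{dr}{r^2}\Big).
\end{equation}
Put $\alpha=f\tau$, $J=1_{\D(0,L)}$ and $\phi_r=r^{-2}\phi(\cdot/r)$. Then
$$
\tau(1_\Omega f)=(\alpha*\phi_s*J)(b)+\big((\alpha-\alpha*\phi_s)*J\big)(b).
$$
The first term is bounded by $C\DD_\tau(u,s)$, which accounts for the first term in \eqref{flux}.

For the second term, denote the Fourier transform by $\mathsf F$. The standard bound on the Bessel function $J_1$ gives $|\mathsf FJ(\xi)|^2\le CL|\xi|^{-3}$. Since $\phi$ is a radial probability density,
$$
|1-\mathsf F\phi(s\xi)|^2|\xi|^{-3}\le C\min(s^3,|\xi|^{-3})\le C\int_0^sr^2|\mathsf F\phi(r\xi)|^2\,dr .
$$
The density of $b$ is at most $CL^{-2}$. By Plancherel's theorem, the mean square of the second term is therefore at most
$$
\frac CL\int_0^sr^2\int_\C|\alpha*\phi_r(v)|^2\,d^2v\,dr .
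$$
The function $\alpha*\phi_r$ is supported in $\D(u,2s)$, and $|\alpha*\phi_r(v)|\le Cr^{-2}\DD_\tau(v,r)$. This proves \eqref{flux}.

For $s\le L$ we have $\mathcal N_s\subset\D(0,3L)$. Apply \eqref{flux} to $\chi^+_{u,s}$ and integrate in $u$ and $s$. By Fubini's theorem, these scales contribute at most $C\SL(\tau)$ to $\E_b\|1_\Omega\tau\|^2$.

For $L\le s\le T$, the functions $\chi^+_{u,s}$ and $1$ agree on $\D(0,2L)\cap\HH\supset\Omega$ with bounded multiples of test functions at $(0,3L)$. For this pair the event $E$ is certain. So \eqref{flux} gives
$$
\E_b\,\tau(1_\Omega\chi^+_{u,s})^2+\E_b\,\tau(\Omega)^2\le C\DD_\tau(0,3L)^2+C\SL(\tau).
$$
Here $\mathcal N_s\subset\D(0,3s)$, and $\int_L^Tds/s=3\log L$. By Proposition~\ref{Prop_local}, this proves the bounds for $1_\Omega\tau$ and $\tau(\Omega)$.

Finally, $\|1_{\HH\setminus\Omega}\tau\|\le\|\tau\|+\|1_\Omega\tau\|$. The same integrations, using $|\tau(\chi^+_{u,s})|\le C\DD_\tau(u,s)$, give $\E\|\tau\|^2\le C\E\SL(\tau)+C\log^3L$.
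\end{proof}

\subsection{The entropy inequality}

\begin{proof}[Proof of Proposition~\ref{Prop_comp}]
The index $i=0$ refers to $\PP^Q$ and $i=1$ to $\PP^{t,F}$. Let $Y_i$ be the part of $X_i$ outside $\Omega$, and let $n_i=X_i(\Omega)$, which is determined by $Y_i$. Put
$$
U_i^{\rm out}:=V_i-\log*\wh Y_i,\qquad g:=U_1^{\rm out}-U_0^{\rm out}.
$$
Let $\Ham_i$ be the Hamiltonian $\Ham$ with $V$ replaced by $U_i^{\rm out}$. Given $b$ and $Y_i$, the points of ensemble $i$ in $\Omega$ have a law $\mu_i$ on $\Omega^{n_i}$, with
$$
d\mu_0\propto e^{-\beta\Ham_0(Z)}\,dZ,\qquad d\mu_1\propto e^{-\beta\Ham_1(Z)+tG_F(Z+Y_1)}\,dZ .
$$
Given $(b,Y_0,Y_1)$, draw $Z_0\sim\mu_0$ and $Z_1\sim\mu_1$ independently, and set $\tilde X_i=Z_i+Y_i$. Then $(b,\tilde X_i)$ has the same law as $(b,X_i)$.
Let $U_i$ be the potential of $\tilde X_i$, and put $m_i=(U_i*\psi_T)(0)$. Let $\KK$ be the sum of the variables $\KK(0,3T)$ of $\tilde X_0$ and $\tilde X_1$.

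\smallskip
\emph{Step 1: the tilt.}
Let $I$ be the set of real $x$ with $\D(x,\ell+1)\cap\HH\subset\Omega$. Its length is between $L/2$ and $3L$. Put
$$
G_I(Z):=\frac t\ell\int_IF(\theta_xZ)\,dx .
$$
The circle $\pa\D(b,L)$ meets $\R$ at an angle of at least $\pi/3$. So, apart from a set of $x$ of length $O(\ell)$, either $x\in I$ or $F(\theta_x(Z+Y_1))$ does not depend on $Z$. Hence, for configurations $Z$ in $\Omega$,
\begin{equation}\label{tilt}
tG_F(Z+Y_1)=G_I(Z)+\text{const}+O(t\ell^2).
\end{equation}
Adding a point changes $G_I$ by at most $C$.

By rotation invariance, $\E F(\theta_x\tilde X_1)=\E^{t,F}F$. By \eqref{F}, the bound on point counts and Proposition~\ref{Prop_trans}, we have $\E F(\theta_x\tilde X_0)=\E^QF+o(1)$ for $|x|\le3L$. Since each $\tilde X_i$ is independent of $b$,
\begin{equation}\label{mean}
\E\big[G_I(Z_0)-G_I(Z_1)\big]=\frac t\ell\,\E|I|\,\big(\E^QF-\E^{t,F}F\big)+o(1).
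\end{equation}

\smallskip
\emph{Step 2: positivity of relative entropy.}
Condition on $(b,Y_0,Y_1)$, and denote conditional expectation by $\E'$. Suppose first that $n:=n_0-n_1\ge0$. Let $\uu$ be the uniform probability measure on $\Omega$. We compare $\mu_0$ with $\mu_1\otimes\uu^{\otimes n}$ on $\Omega^{n_1}\times\Omega^n$, whose points we write as $(Z,P)$. Up to a constant, the logarithm of the ratio of the two densities is
$$
\Lambda(Z,P)=\beta\big(Z(g)-\mathcal J(Z,P)\big)-tG_F(Z+Y_1),
$$
where
$$
\mathcal J(Z,P):=\Ham_0(Z+P)-\Ham_0(Z)=\sum_{q\in P}\Big(U_0^{\rm out}(q)-\sum_{z\in Z}\g(q,z)-\log\im q\Big)-\sum_{\{q,q'\}\subset P}\g(q,q').
$$
The function $\Lambda$ has only logarithmic singularities, so it is integrable for both measures. Both relative entropies are non-negative. Therefore
\begin{equation}\label{entropy}
\int\Lambda\,d\mu_0\ \ge\ \int\Lambda\,d(\mu_1\otimes\uu^{\otimes n}).
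\end{equation}

Under $\mu_0$ we have $Z+P=Z_0$, and $P$ is a uniformly chosen subset of size $n$. The function $U_0^{\rm out}-\sum_{z\in Z}\g(\cdot,z)$ has Laplacian at most $2$. So its value at $q\in P$ is at least its $\phi$-average about $q$, minus a constant. This average equals
$$
(U_0*\phi)(q)+\sum_{q'\in P}(\g(\cdot,q')*\phi)(q)\ \ge\ m_0-C\KK-Cn .
$$
Since $\log\im q$ and $\g(q,q')$ are at most $C\log L$, it follows that
$$
\mathcal J\ge nm_0-C(n\KK+n^2\log L).
$$
Under $\mu_1\otimes\uu^{\otimes n}$ we have $Z=Z_1$ and $U_0^{\rm out}-\sum_{z\in Z}\g(\cdot,z)=U_1-g$. So the average of $\mathcal J$ over $P$ is at most
$$
nm_1-n\,\uu(g)+C(n\KK+n^2\log L).
$$
Define
$$
\alpha:=\Big(1-\frac n{n_0}\Big)Z_0-Z_1-n\,\uu ,
$$
with $n/n_0=0$ if $n_0=0$. This signed measure on $\Omega$ has total mass $-n$ and total variation at most $CL^2\KK$. Inserting the above bounds and \eqref{tilt} into \eqref{entropy}, we get
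\begin{equation}\label{step2}
\E'\big[G_I(Z_0)-G_I(Z_1)\big]\le\beta\,\E'\big[\alpha(g)+n(m_1-m_0)\big]+C\,\E'[n\KK+n^2\log L]+Ct\ell^2 .
\end{equation}

\smallskip
\emph{Step 3: the interaction across the circle.}
By \eqref{split} and \eqref{V}, uniformly on $\Omega$,
$$
g=\kk_{<T}*(\wh Y_1-\wh Y_0)+g*\psi_T+o(1).
$$
Moreover,
$$
g*\psi_T=(U_1-U_0)*\psi_T+(\log*\psi_T)*(\wh Z_1-\wh Z_0).
$$
On $\Omega$ we have $U_i*\psi_T=m_i+O(\KK L/T)$. On $\D(0,4L)$ we have $\log*\psi_T=\lambda+O(L^2/T^2)$, with a constant $\lambda=O(\log L)$. As $T=L^4$, this gives
$$
g*\psi_T=m_1-m_0-2n\lambda+O(\KK L^{-3})\quad\text{on }\Omega .
$$
Since $\alpha$ has mass $-n$, the terms $n(m_1-m_0)$ cancel in \eqref{step2}. Using \eqref{CS}, we arrive at
\begin{equation}\label{step3}
\E'\big[G_I(Z_0)-G_I(Z_1)\big]\le C\,\E'\big[\|\alpha\|\,\|Y_0-Y_1\|+n^2\log L+\KK^2\big]+Ct\ell^2+o(1)\,\E'\KK .
\end{equation}

To estimate $\alpha$, put $\alpha_i=Z_i-1_\Omega\varrho$ and write
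$$
\alpha=\Big(1-\frac n{n_0}\Big)\alpha_0-\alpha_1-\Big(\frac n{n_0}\varrho(\Omega)+n\Big)\uu .
$$
We have $\frac n{n_0}\varrho(\Omega)\le n+|\alpha_0(\Omega)|$. Also $\|\uu\|^2\le C\log L$, because $\uu(\chi^+_{u,s})\le C\min(1,s^2/L^2)$ and $\mathcal N_s$ has area at most $Cs(s+L)$. Hence
\begin{equation}\label{alpha}
\|\alpha\|\le\|\alpha_0\|+\|\alpha_1\|+C\sqrt{\log L}\,\big(|n|+|\alpha_0(\Omega)|+|\alpha_1(\Omega)|\big).
\end{equation}

If $n_1>n_0$, we compare $\mu_1$ with $\mu_0\otimes\uu^{\otimes(n_1-n_0)}$ instead. The energy terms are estimated as before, with the indices exchanged. The tilt now enters $\Lambda$ as $+tG_F(Z+P+Y_1)$, and the two ensembles have changed sides in \eqref{entropy}. So \eqref{step3} and \eqref{alpha} hold in the same form.

\smallskip
\emph{Step 4: conclusion.}
Put $\Sigma:=\E\SL(X_0-X_1)+\log^2L$, so that $\Sigma\le CL\log L$ by \eqref{apriori}. Lemma~\ref{Lem_flux} applied to $X_0-X_1$ gives
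$$
\E\|Y_0-Y_1\|^2+\E n^2\le C\Sigma\log L .
$$
The same lemma applied to $\tilde X_i-\varrho$, together with \eqref{apriori} and \eqref{alpha}, gives $\E\|\alpha\|^2\le CL\log^CL$. Taking expectations in \eqref{step3} and using the Cauchy--Schwarz inequality, we obtain
$$
\E\big[G_I(Z_0)-G_I(Z_1)\big]\le C\sqrt{L\Sigma}\,\log^CL+Ct\ell^2+o(1).
$$
Since $\E|I|\ge L/2$, the proposition follows from \eqref{mean}.
\end{proof}

\end{document}
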